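# Shortest closed geodesics with at least k self-intersections have at most k+1

Claude

*Autonomous unpublished manuscript*

**Abstract.** On any orientable complete hyperbolic surface, a shortest primitive closed geodesic with at least $k$ self-intersections has at most $k+1$ of them. The best general bound previously established was $128k+O(k^{3/4})$. Our result proves the conjecture of Erlandsson and Parlier that this number is asymptotic to $k$, and disproves their prediction that its excess over $k$ is unbounded on compact surfaces. It holds for all Riemannian metrics. It follows from a sharp cut-and-paste theorem for curves, proved by deforming the crossing angles linearly until one of them vanishes.

## 1. Introduction

Throughout, $S$ is a connected orientable surface without boundary and with non-abelian fundamental group. It may have infinite type. Hyperbolic surfaces with closed geodesic boundary are covered by attaching funnels.

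A *curve* is a nontrivial free homotopy class of unoriented loops. It is *primitive* if it is not a proper power. Its self-intersection number $i(\gamma)$ is the least number of double points of a representative in general position. For a primitive closed hyperbolic geodesic, this is its number of self-intersections counted with multiplicity.

Let $X$ be $S$ with a Riemannian metric, and let $k\ge1$. A *$k$-systole* is a shortest loop among those representing primitive curves with $i\ge k$. These exist, for example, when $X$ is closed, or complete hyperbolic of finite type. Let $I_k(X)$ be the largest self-intersection number of a $k$-systole. Trivially $I_k(X)\ge k$.

### Previous results

For complete hyperbolic $X$, the following were known.

* Buser [Bu] proved $I_1(X)=1$. For finite area, Basmajian [Ba] bounded $I_k(X)$ in terms of $k$ and the topology.
* Erlandsson and Parlier [EP] proved a universal linear bound, which in their 2016 preprint reads
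$$I_k(X)\le 31\sqrt{k+\tfrac14}\,\Big(16\sqrt{k+\tfrac14}+1\Big).$$
They conjectured that $I_k(X)/k\to1$, and proved this for finite-type surfaces with a cusp. They also predicted that $\limsup_k\,(I_k(X)-k)=\infty$ for compact $X$.
* Vo [V] proved $I_k(X)=k$ when $X$ has finite type and a cusp, and $k$ exceeds a constant depending on $X$.
* Chen [C] improved the universal bound to
$$I_k(X)<32\big((4k+1)^{1/2}+3(4k+1)^{1/4}\big)^2=128k+O(k^{3/4}).$$

Arenas and Neumann-Coto [AN] treated the analogous problem for arcs. They obtained $k$ for fixed endpoints and at most $k+1$ for free endpoints, together with partial results for closed curves.

The preprint [P] announced $I_k(X)=k$. Its proof rests on the claim that smoothing a suitable crossing of a primitive curve gives a primitive curve with exactly one fewer self-intersection. That claim is false, as the example in Section 5 shows. (The argument assumes that two vertices of a quadrilateral lying over the smoothed crossing are opposite. They can also be adjacent, as in the trapezia of [AN].) The later papers [AN] and [C] treat the problem as open.

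### New results

**Theorem 1.** *For every Riemannian metric on $S$ and every $k\ge1$, each $k$-systole has self-intersection number $k$ or $k+1$. In particular, whenever $k$-systoles exist on an orientable complete hyperbolic surface $X$,*
$$I_k(X)\le k+1.$$

So the conjecture $I_k(X)/k\to 1$ holds uniformly in $X$, and the prediction of unbounded excess fails for every $X$.

Theorem 1 comes from a topological statement. Say that a loop is *assembled from* a loop $c$ if it is a concatenation of finitely many subarcs of $c$, possibly reversed, whose parameter intervals have disjoint interiors. Such a loop is no longer than $c$ in any metric.

**Theorem 2.** *Let $\gamma$ be a primitive curve with $i(\gamma)=n\ge1$. There is a primitive curve $\gamma'$ with*
$$i(\gamma')\in\{n-1,\;n-2\}$$
*such that from every loop representing $\gamma$ one can assemble a loop representing $\gamma'$. The alternative $n-2$ cannot be omitted.*

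The method also answers Question 1 of [AN] for a single primitive closed curve.

**Theorem 3.** *Let $c$ be a general-position representative of a primitive curve $\gamma$ with exactly $i(\gamma)\ge1$ crossings. Then some smoothing of $c$ at one crossing has primitive components and has the least number of crossings in its homotopy class.*

We do not decide whether the value $k+1$ ever occurs in Theorem 1. Corollary 11 shows that it cannot occur for two consecutive values of $k$.

### The idea

By Gauss–Bonnet, the crossing angles of a closed geodesic satisfy one strict linear inequality for each complementary disc. These inequalities alone force minimal position, whether or not the angles come from a metric. There are fewer discs than crossings, so we can vary the angles, keeping the angle sum of every disc constant, until some angle is zero. Smoothing that crossing preserves the inequalities. If it splits the curve into two components that cross, a second deformation lets us join them again.

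Extremal hyperbolic angles were used to select smoothings in [P] and [AN], and Hass and Scott [HS] used angle inequalities to study configurations of geodesics. Treating angles as linear variables is familiar from Rivin [R] and Kenyon–Schlenker [KS]. The proofs below use only standard facts about surfaces.

## 2. Admissible diagrams

Fix an orientation and an auxiliary complete hyperbolic metric on $S$, so that $S=\mathbb H/\Gamma$.

A *diagram* $D$ is an immersion of finitely many circles in $S$ whose only multiple points are transverse double points, called *crossings*. The immersed circles are its *components*. Its *edges* are the arcs between consecutive crossings. Its *faces* are the components of $S\setminus D$, and a *disc face* is one homeomorphic to an open disc. There are finitely many faces, and each disc face is bounded by a single closed walk in $D$. Each crossing has four *corners*, each lying in a face.

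An *angle function* $\alpha$ assigns a number in $[0,\pi]$ to each corner, so that adjacent corners at a crossing have sum $\pi$. Opposite corners then have equal angles. If $D$ has $n$ crossings, its angle functions form a cube $[0,\pi]^n$. For a face $f$, put
$$\tau_\alpha(f)=\sum_{\text{corners }z\text{ of }f}\big(\pi-\alpha(z)\big).$$

**Definition.** An angle function $\alpha$ is *admissible* if $\tau_\alpha(f)>2\pi$ for every disc face $f$. A diagram is *admissible* if it has an admissible angle function.

The angles $0$ and $\pi$ are allowed. Since admissibility consists of finitely many strict inequalities, we may always move the angles at any chosen crossings into $(0,\pi)$ while leaving the others fixed.

**Lemma 4.** *Every primitive curve $\gamma$ with $i(\gamma)\ge1$ is represented by an admissible diagram.*

*Proof.* A primitive parabolic class is simple, so $\gamma$ is represented by a closed geodesic $c$. As $\gamma$ is primitive, $c$ has finitely many multiple points and its branches there are pairwise transverse.

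Choose $r>0$ so that the balls $B(x,3r)$ about the multiple points are embedded, are disjoint, and meet $c$ only in diameters. Move each diameter slightly, keeping it geodesic in $B(x,r)$ and fixed outside $B(x,2r)$. This gives a diagram $D$ with all crossings in the balls $B(x,r)$, and the perturbation can be arbitrarily $C^2$-small.

The annuli $B(x,2r)\setminus B(x,r)$ are cut by $D$ into sectors. For all small perturbations, their areas are at least some fixed $A>0$. Take the perturbation so small that the geodesic curvature $\kappa$ satisfies $\int_D|\kappa|<A/2$.

Let $\alpha$ be given by the hyperbolic angles of $D$. For a disc face $f$, Gauss–Bonnet gives
$$\tau_\alpha(f)=2\pi+\operatorname{area}(f)-\int_{\partial f}\kappa .$$
If $f$ contains no sector, its sides are geodesic and the integral vanishes. Otherwise $\operatorname{area}(f)\ge A$, while the integral is less than $A$ because $\partial f$ traverses each edge at most twice. In both cases $\tau_\alpha(f)>2\pi$. ∎

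A *lift* of $D$ is a complete lift to $\mathbb H$ of one of its components. A lift of an essential component is invariant under a nontrivial element of $\Gamma$. Its ends converge to the fixed points of that element, which we call its *endpoints*. Two lifts are *linked* if they have four distinct endpoints that alternate on $\partial\mathbb H$.

**Lemma 5.** *Let $D$ be admissible.*

1. *All components are essential, all lifts are embedded lines, and two distinct lifts meet at most once.*
2. *Two distinct lifts that meet are linked.*
3. *Every component is primitive.*
4. *$D$ has the least number of crossings in its homotopy class, and so does each of its components.*

*Proof.* (1) Choose an admissible $\alpha$ with values in $(0,\pi)$, and lift it to the preimage $\widetilde D\subset\mathbb H$. Let $P$ be a simple closed curve in $\widetilde D$, bounding a disc $\Delta$. We claim that $P$ turns at three or more crossings.

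A face $f$ of $\widetilde D$ in $\Delta$ is bounded. It therefore has trivial stabilizer and projects homeomorphically onto a face of $D$. It satisfies $\tau_\alpha(f)\ge 2\pi\chi(f)$: for discs this follows from admissibility, and otherwise $\chi(f)\le0$.

Let $V$ and $E$ count the crossings and edges in the interior of $\Delta$, and let $m$ count the crossings on $P$. Circles without crossings have Euler characteristic zero and are not counted. Then $\sum_f\chi(f)=1-V+E$, and $\Delta$ contains $2E+m$ corners. For a crossing $v$ on $P$, let $\alpha_\Delta(v)$ be the sum of the angles at $v$ inside $\Delta$. We obtain
$$2\pi(1-V+E)\le\sum_f\tau_\alpha(f)=\pi(2E+m)-2\pi V-\sum_{v\in P}\alpha_\Delta(v),$$
that is,
$$\sum_{v\in P}\big(\pi-\alpha_\Delta(v)\big)\ge2\pi .$$
A term is zero where $P$ goes straight and is less than $\pi$ where $P$ turns. This proves the claim.

A lift that closes up or meets itself contains a simple closed curve with at most one turn. If two embedded lifts meet twice, two intersection points consecutive on one of them give a simple closed curve with two turns. The claim excludes both possibilities.

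(2) The stabilizer in $\Gamma$ of a point of $\partial\mathbb H$ is cyclic. So two lifts with a common endpoint are invariant under a common nontrivial element. Their intersection is then empty or infinite, hence empty by (1). Two unlinked lifts without a common endpoint cross an even number of times, by the Jordan curve theorem. This includes the parabolic case, where the two endpoints of a lift coincide. By (1), such lifts are also disjoint.

(3) Suppose a component represents $h^d$ with $d\ge2$, and let $u$ be the corresponding $h^d$-invariant lift. The lift $hu$ is distinct from $u$, since $D$ has only finitely many multiple points. It has the same endpoints, so it is disjoint from $u$ by (2).

In the annulus $\mathbb H/\langle h^d\rangle$, these lifts project to disjoint essential simple closed curves $\sigma$ and $h\sigma$. As $h$ preserves each end of the annulus, it maps one side of $\sigma$ properly into itself. This is impossible, because $h$ acts on the annulus with finite order.

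(4) By (1) and (2), distinct crossings of $D$ determine distinct $\Gamma$-orbits of unordered pairs of linked lifts. A homotopy preserves endpoints, and linked lifts must meet. So every homotopic diagram has at least one crossing for each of these orbits. The same argument applies to each component. ∎

## 3. Flat smoothings

There are two *smoothings* at a crossing. Each *opens* one pair of opposite corners, joining them by a band, and rounds off the other pair.

At a self-crossing of a component, one smoothing keeps that component in one piece. The other splits it into the two loops based at the crossing. At a crossing of two different components, both smoothings merge them into one.

**Definition.** A smoothing of $D$ is *flat* if some admissible angle function on $D$ vanishes on the two opened corners.

**Lemma 6.** *A diagram obtained by a flat smoothing is admissible.*

*Proof.* Take an admissible $\alpha$ vanishing on the opened corners, and keep its values at all other crossings. The rounded corners had angle $\pi$ and contributed nothing to $\tau_\alpha$. So every face not containing the band keeps its topological type and its value of $\tau_\alpha$.

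If the face containing the band is a disc, it was formed from two distinct disc faces $f_1,f_2$. Each opened corner contributed $\pi$, so the new value is
$$\tau_\alpha(f_1)+\tau_\alpha(f_2)-2\pi>2\pi. \qquad ∎$$

The next lemma is the main step.

**Lemma 7.** *An admissible diagram $D$ with one component and $n\ge1$ crossings has a flat smoothing.*

*Proof.* Let $F$ be the number of disc faces, and let $W$ be the union of these faces with a closed regular neighbourhood of $D$. Then $W$ is a compact connected orientable surface. Since $D$ has $2n$ edges, $\chi(W)=F-n$.

The surface $W$ is not a sphere or a torus, since it would then equal $S$. Nor is it a disc or an annulus. In that case each component of its preimage in $\mathbb H$ would have cyclic stabilizer, so the two lifts through a crossing would have the same endpoints, contrary to Lemma 5. Hence $\chi(W)<0$, that is, $F<n$.

For each of the $F$ disc faces $f$, the function $\alpha\mapsto\tau_\alpha(f)$ is affine in the $n$ angle coordinates. As $F<n$, through any admissible $\alpha$ there is a line in $\mathbb R^n$ on which all these functions are constant. This line meets the boundary of the cube $[0,\pi]^n$. A point of intersection is an admissible angle function that vanishes on some pair of opposite corners. ∎

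The following is a version for admissible diagrams of [AN, Theorem D].

**Lemma 8.** *Let $D$ be an admissible diagram with two components $a,b$ that cross each other. Then $D$ has a flat smoothing at a crossing of $a$ with $b$.*

*Proof.* Call a corner at such a crossing *positive* if, turning counterclockwise through it, one passes from $a$ to $b$. Otherwise call it *negative*. Adjacent corners have opposite signs.

The boundary walk of a disc face changes from $a$ to $b$ as often as from $b$ to $a$. So each disc face has equally many positive and negative corners.

Take an admissible $\alpha$, and let $t$ be its least value on a positive corner. Subtract $t$ from every positive corner and add $t$ to every negative corner. The result is an angle function with the same value of $\tau$ on every disc face, and it vanishes on a positive corner. ∎

It remains to avoid smoothings that split the curve into two disjoint non-simple pieces.

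**Lemma 9.** *An admissible diagram $D$ with one component and at least one crossing has a flat smoothing whose result has one of the following forms:*

* **(a)** *one component;*
* **(b)** *two components that cross each other;*
* **(c)** *two disjoint components, one of which has no crossings.*

*Proof.* Suppose not. Then every flat smoothing gives two disjoint components, each with a crossing. Flat smoothings exist by Lemma 7. Among all components of all flat smoothings, choose one, $b$, with the fewest crossings. Say it comes from the smoothing $D'=a\sqcup b$ at the crossing $p$. Choose an admissible $\alpha$ on $D$ that vanishes on the corners opened at $p$ and takes values in $(0,\pi)$ at every other crossing.

By Lemmas 6 and 5, $D'$ is admissible and $a$ is essential. So $a$ does not lie in a disc face of the diagram $b$. Every disc face of $b$ is therefore a face of $D'$, and $b$ is admissible. By Lemma 7, $b$ has an admissible angle function $\beta$ that vanishes on a pair of corners at some crossing $q$.

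Define $\alpha'$ on $D$ to equal $\beta$ at the crossings of $b$, and $\alpha$ at $p$ and at the crossings of $a$. We check that $\alpha'$ is admissible. Let $f$ be a disc face of $D$. Its boundary walk switches between the loops $a$ and $b$ exactly at the corners opened at $p$. So $f$ contains both of these corners or neither.

* Suppose it contains neither. After rounding any corners at $p$, which contribute zero, $f$ is a disc face of $D'$ bounded by $a$ alone or by $b$ alone. In the first case $\tau_{\alpha'}(f)=\tau_\alpha(f)>2\pi$. In the second it is a disc face of $b$, and $\tau_{\alpha'}(f)=\tau_\beta(f)>2\pi$.
* Suppose it contains both. Together they contribute $2\pi$. The boundary walk also contains an edge of the loop $a$ issuing from $p$. Since $a$ has crossings, the other end of this edge is a crossing of $a$. The corner of $f$ there contributes a positive amount, so $\tau_{\alpha'}(f)>2\pi$.

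Thus $D$ has a flat smoothing at $q$. By our supposition, it splits $D$ into the two loops based at $q$. Both passages through $q$ belong to $b$, so one of these loops is a subloop of $b$. Its crossings are crossings of $b$ other than $q$. This contradicts the choice of $b$. ∎

## 4. Proofs of the theorems

We first transfer smoothings from an admissible diagram to arbitrary representatives. Statements of this kind appear in [N] and [AN]. We give a direct proof that needs no general position assumption on the representatives.

**Lemma 10.** *Let $D'$ be a smoothing of an admissible diagram $D$ at a crossing $p$. Let $c$ be any collection of loops homotopic to $D$. Then one can cut $c$ at two parameter values with the same image, and reconnect the ends, to obtain a collection homotopic to $D'$.*

*Proof.* Parametrize each circle by $\mathbb R/\mathbb Z$. Let $u_0,v_0:\mathbb R\to\mathbb H$ be the two lifts through a point over $p$, with $u_0(s_0)=v_0(t_0)$. Lift a homotopy from $D$ to $c$ to obtain $u_\lambda,v_\lambda$ for $\lambda\in[0,1]$. There are $g,g'\in\Gamma$, independent of $\lambda$, with
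$$u_\lambda(s+1)=g\,u_\lambda(s),\qquad v_\lambda(t+1)=g'\,v_\lambda(t).$$
In the disc model of $\mathbb H$, put
$$\Phi_\lambda(s,t)=u_\lambda(s)-v_\lambda(t)\in\mathbb C .$$

By Lemma 5, $g$ and $g'$ are hyperbolic with four distinct fixed points. The maps $u_\lambda,v_\lambda$ stay uniformly close to constant-speed parametrizations of the two axes. So the zeros of all the $\Phi_\lambda$ lie in one bounded open square $\Omega$. Also by Lemma 5, $\Phi_0$ has exactly one zero, and it is transverse.

*Case 1: $p$ lies on two different components.* By homotopy invariance of the degree on $\Omega$, $\Phi_1$ has a zero. At any zero of $\Phi_0$ or $\Phi_1$, the two loops based at the corresponding point represent $g$ and $g'$. The two reconnections represent $gg'$ and $gg'^{-1}$, for $c$ just as for $D$.

*Case 2: $p$ is a self-crossing.* Choose the parametrizations so that $0<s_0-t_0<1$ and $v_\lambda=hu_\lambda$, where $h\in\Gamma\setminus\langle g\rangle$. Neither $h$ nor $g^{-1}h$ fixes a point of $\mathbb H$. So no $\Phi_\lambda$ vanishes on the lines $s-t=0$ and $s-t=1$. Invariance of the degree on $\Omega\cap\{0<s-t<1\}$ gives a zero of $\Phi_1$ in that region.

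At any zero of $\Phi_0$ or $\Phi_1$ in that region, the intervals $[t,s]$ and $[s,t+1]$ give loops with a common base point, representing $h$ and $gh^{-1}$. The two reconnections represent the pair $\{h,gh^{-1}\}$ and the single curve $gh^{-2}$, again for $c$ just as for $D$. ∎

**Proof of Theorem 2.** By Lemmas 4 and 5, $\gamma$ is represented by an admissible diagram $D$ with exactly $n$ crossings. Let $D'$ be the flat smoothing given by Lemma 9. It is admissible by Lemma 6 and has $n-1$ crossings.

* In case (a), let $\gamma'$ be the class of $D'$.
* In case (b), apply Lemma 8 to $D'$. By Lemma 6, the result is an admissible diagram with one component and $n-2$ crossings. Let $\gamma'$ be its class.
* In case (c), discard a component without crossings, and let $\gamma'$ be the class of the other.

By Lemma 5, $\gamma'$ is primitive, and $i(\gamma')$ equals $n-1$, $n-2$ or $n-1$ respectively. Given any loop representing $\gamma$, apply Lemma 10 once, or twice in case (b), and discard the corresponding component in case (c). This assembles a loop representing $\gamma'$. The last assertion of the theorem is Proposition 12 below. ∎

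**Proof of Theorem 1.** Let $c$ be a $k$-systole representing $\gamma$, and suppose $i(\gamma)\ge k+2$. By Theorem 2 we can assemble from $c$ a loop $c'$ representing a primitive curve $\gamma'$ with
$$k\le i(\gamma')<i(\gamma).$$
The loop $c'$ is no longer than $c$, so it is also a $k$-systole and has the same length. Both loops minimize length in their homotopy classes. Parametrized by arclength, both are therefore closed geodesics. They share a nondegenerate arc and have equal length, so they coincide up to shifting and reversing the parameter. Hence $\gamma'=\gamma$, a contradiction. ∎

**Proof of Theorem 3.** Represent $\gamma$ by an admissible diagram (Lemma 4) and take a flat smoothing $D'$ (Lemma 7). By Lemmas 6 and 5, its components are primitive and its $i(\gamma)-1$ crossings are the least possible. By Lemma 10, some smoothing of $c$ is homotopic to $D'$. That smoothing also has $i(\gamma)-1$ crossings. ∎

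Let $s_k(X)$ and $s_{\ge k}(X)$ be the infima of the lengths of loops representing primitive curves with $i=k$ and with $i\ge k$. The first part of the next corollary applies even when no $k$-systole exists.

**Corollary 11.** *For every Riemannian metric on $S$ and every $k\ge1$,*
$$s_{\ge k}(X)=\min\{s_k(X),\,s_{k+1}(X)\}.$$
*If $k$-systoles exist, then $I_k(X)=k$ or $I_{k+1}(X)=k+1$.*

*Proof.* Start from a loop with $i\ge k+2$ and apply Theorem 2 repeatedly. The length never increases, and $i$ drops by one or two at each step, so it reaches $k$ or $k+1$. This gives the formula.

If $I_k(X)\neq k$, some $k$-systole has $i=k+1$. It is then a $(k+1)$-systole, and every $(k+1)$-systole is a $k$-systole. Hence $I_{k+1}(X)=k+1$. ∎

## 5. Sharpness of Theorem 2

Let $S$ be the interior of a pair of pants. Write $\pi_1(S)=\langle x,y\rangle$, where $x$, $y$ and $xy$ are the peripheral classes.

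**Proposition 12.** *The curve $w=x^2yxy^2xy$ is primitive and has $i(w)=6$. No primitive curve with self-intersection number $5$ can be assembled from an admissible diagram representing $w$.*

*Proof.* We count linked pairs of lifts, as in Cohen–Lustig [CL]. The surface retracts onto a rose with petals $x,y$, whose half-edges have cyclic order $x_{\rm out},x_{\rm in},y_{\rm out},y_{\rm in}$. A primitive cyclic word in positive powers of $x$ and $y$ lifts to lines in the planar tree covering the rose. Its self-intersection number is the number of orbits of linked pairs of these lines.

Each line turns one way, say left, at $xx$ and $yy$, and the other way at $xy$ and $yx$. So two lines with no common edge are unlinked. Two lines sharing a maximal segment are linked exactly when the one that enters by a left turn leaves by a right turn.

The crossings therefore correspond to the pairs of positions $(j,l)$ in the cyclic word such that:

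* the letters at $j$ and $l$ are equal;
* the letter at $j$ repeats its predecessor, and the letter at $l$ does not;
* on reading forward from $j$ and from $l$ to the first disagreement, it is the reading from $j$ that changes letter.

By the proof of Lemma 10, the two loops at such a crossing are the words obtained by cutting just before $j$ and just before $l$. The first two conditions alone give
$$i\le n_{xx}\,n_{yx}+n_{yy}\,n_{xy},\tag{$*$}$$
where $n_{uv}$ counts the cyclic occurrences of $uv$.

The word $w=xxyx\,yyxy$ is not a proper power. The pairs satisfying the first two conditions are
$$(2,1),\ (2,4),\ (2,7),\ (6,5),\ (6,8),\ (6,3).$$
All six satisfy the third condition, so $i(w)=6$. For the first three, the loops $A,B$ and the one-component smoothing $A^{-1}B$ are as follows.

| crossing | $A$ | $B$ | $A^{-1}B$ |
|---|---|---|---|
| $(2,1)$ | $x$ | $xyxy^2xy$ | $(yxy)^2$ |
| $(2,4)$ | $xy$ | $xy^2xyx$ | $(yx)^2$ |
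| $(2,7)$ | $xyx$ | $xyxy^2$ | $y^2$ |

The other three are obtained by exchanging $x$ and $y$. Thus every one-component smoothing is a square. By $(*)$, each of the loops $A,B$ has $i\le4$.

Let $D$ be an admissible diagram for $w$, so $D$ has six crossings. A loop assembled from $D$ is a closed walk using each edge at most once. After its corners are rounded, it has a crossing only where it passes straight through a crossing of $D$ twice. If its class has $i=5$, this happens at five or more crossings of $D$. The walk is then $D$ itself, a one-component smoothing of $D$, or one of the two loops at a crossing. None of these represents a primitive curve with $i=5$. ∎
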